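\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\gH}{\nabla_H}
\newcommand{\LH}{\Delta_H}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title[Symmetry breaking in Heisenberg balls]{Failure of the Gidas--Ni--Nirenberg theorem in balls of the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gidas--Ni--Nirenberg symmetry theorem fails for the sub-Laplacian of every Heisenberg group, for both standard notions of ball. In the Carnot--Carath\'eodory ball, the Dirichlet problem for an autonomous cubic equation has a positive solution which is not invariant under rotations. In the Kor\'anyi ball, the least energy solutions lose this invariance for a $C^1$ nonlinearity which is a nonincreasing function of the gauge. Both results come from a comparison between the shape of the metric ball and those of the Kor\'anyi and Pansu balls.
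\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether positive solutions of semilinear Dirichlet problems in a ball of the Heisenberg group $\Hn=\mathbb C^n\times\R$ inherit the rotational symmetry of the ball. We prove that, under the hypotheses which guarantee symmetry in Euclidean space, they need not do so. This holds in every dimension.

The Euclidean result is the following.

\begin{theorem}[Gidas--Ni--Nirenberg \cite{GNN}, see also \cite{BN}]\label{T:GNN}
Let $f(r,u)$ be of class $C^1$ and nonincreasing in $r$. Every positive classical solution of $-\Delta u=f(|x|,u)$ in the unit ball of $\R^N$ which vanishes on the boundary is radial.
\end{theorem}

In $\Hn$ the Laplacian is replaced by the sub-Laplacian $\LH$, and the rotations are the maps $(z,t)\mapsto(Az,t)$ with $A\in U(n)$. The conclusion corresponding to Theorem \ref{T:GNN} is that $u$ is \emph{cylindrical}, that is, a function of $|z|$ and $t$. There are two standard unit balls, both invariant under rotations: the ball $B$ of the Carnot--Carath\'eodory distance, and the ball $K_1$ of the Kor\'anyi gauge $\rho=(|z|^4+t^2)^{1/4}$.

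The lack of such a symmetry theorem is a long-standing obstacle in the subject. No reflection in a hyperplane preserves $\LH$, and the moving plane arguments of Birindelli and Prajapat \cite{BP} and of Garofalo and Vassilev \cite{GV} apply to solutions already known to be radial in $z$. A rotational invariance is likewise assumed in the recent Liouville theorem of \cite{ZCWZ}. Without such a hypothesis, symmetry has been obtained for particular problems. These include the CR Yamabe equation on $\Hn$ \cite{JL,CLMR,JLi} and on the punctured group \cite{Sing}, ground states in high dimension \cite{GS}, and certain overdetermined problems \cite{MT}. In the negative direction, Birindelli and Lanconelli \cite{BiL} disproved a one-dimensional symmetry statement of De Giorgi type, by means of a cylindrical entire solution. To our knowledge, the analogue of Theorem \ref{T:GNN} had been neither proved nor disproved in $B$ or in $K_1$. We disprove it in both.

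\begin{theorem}\label{T:intro}
Let $n\ge1$.
\begin{enumerate}
\item (Metric ball) There are $\mu>0$ and $a\in(0,\frac12)$ such that the Dirichlet problem for
\[
-\LH u=\mu\,u(1-u)(u-a)\quad\text{in }B
\]
has a positive solution which is not cylindrical.
\item (Kor\'anyi ball) There is a $C^1$ function $f(r,u)$, nonincreasing in $r$, such that the Dirichlet problem for
\[
-\LH u=f(\rho,u)\quad\text{in }K_1
\]
has a positive solution in $C^\infty(K_1)\cap C(\overline{K_1})$ which is not cylindrical.
\end{enumerate}
\end{theorem}

The nonlinearities are described in Theorems \ref{T:metric} and \ref{T:koranyi}. In both examples they change sign. We do not decide whether symmetry holds for nonnegative nonlinearities, nor whether it holds for autonomous equations in the Kor\'anyi ball; see Remark \ref{R:open}.

The geometric reason for Theorem \ref{T:intro} is that $B$ has a conical dent at each pole. The singular shape of $B$ at the poles is also behind the failure of the Besicovitch covering property \cite{Ri}. Here it implies that the largest Kor\'anyi ball, and the largest Pansu ball, which can be translated into $B$ are not centered on the axis of $B$. For (1), we transfer this fact to the equation through the Modica--Mortola approximation of the perimeter \cite{MM,MSC}, Monti's isoperimetric theorem for cylindrical sets \cite{Mo}, and monotone iteration \cite{Am}. For (2), we use upper and lower exponential bounds, with matching exponents, for the ground states on $\Hn$. They show that the far level sets of a ground state behave like metric balls. Comparing a symmetric energy level with an unrestricted one is a classical way to break symmetry. In $\R^N$ it applies when the hypotheses of Theorem \ref{T:GNN} fail, as for annuli \cite{Co} or increasing weights \cite{SSW}.

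Section 2 fixes the notation, records the known results we use, and states the main theorems. Section 3 contains the comparison of balls. Sections 4 and 5 treat the metric ball. Sections 6 and 7, which do not depend on those two, treat the Kor\'anyi ball.

\section{The Heisenberg group and main results}

The group law and the dilations of $\Hn$ are
\[
(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im}z\cdot\overline{z'}),\qquad \delta_s(z,t)=(sz,s^2t).
\]
Lebesgue measure is a Haar measure, and $|\delta_sA|=s^Q|A|$ with $Q=2n+2$. We call $\{z=0\}$ the \emph{axis}. With $X_j=\partial_{x_j}+2y_j\partial_t$ and $Y_j=\partial_{y_j}-2x_j\partial_t$, we set
\[
\gH=(X_1,\dots,X_n,Y_1,\dots,Y_n),\qquad \LH=\sum_{j=1}^n(X_j^2+Y_j^2).
\]
The associated Carnot--Carath\'eodory distance is denoted by $d$, its open balls by $B(x,r)$, and $B=B(0,1)$. Left translations and rotations preserve $d$ and $\LH$. The explicit form of the geodesics \cite{Ga} gives
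\begin{equation}\label{ball}
B=\{|z|<1,\ |t|<\tau(|z|)\},\qquad \tau\Big(\frac{\sin\theta}{\theta}\Big)=\frac{\theta-\sin\theta\cos\theta}{\theta^2},\quad 0<\theta\le\pi .
\end{equation}
In particular $d(0,(0,t))=\sqrt{\pi|t|}$, and $d(0,(z,t))\ge|z|$ with equality for $t=0$. The Kor\'anyi and Pansu balls of radius $r$ are
\[
K_r=\{\rho<r\},\qquad P_r=\{|z|<r,\ |t|<r^2\phi(|z|/r)\},\qquad \phi(s)=\arccos s+s\sqrt{1-s^2}.
\]
Note that $\phi(0)=\pi/2$ and $\phi'(s)=-2s^2/\sqrt{1-s^2}$.

For an open set $\Omega$, let $S^1_0(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm given by
\[
\|u\|^2=\int\big(|\gH u|^2+u^2\big),
\]
and let $S^1=S^1_0(\Hn)$. Functions on $\Omega$ are extended by zero. A solution of a Dirichlet problem in $\Omega$ is a weak solution in $S_0^1(\Omega)$. We use the following standard facts \cite{FS,GL,CDG,GN}.
\begin{itemize}
\item[(i)] For $2\le q<2Q/(Q-2)$, the space $S^1$ embeds in $L^q$, and compactly in $L^q_{\rm loc}$. A bounded family of functions in $L^1$ with supports in a fixed bounded set and with $\int|\gH v|$ bounded is relatively compact in $L^1$.
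\item[(ii)] The fundamental solution of $-\LH$ is a positive multiple of $\rho^{2-Q}$.
\item[(iii)] Let $\Omega$ be a bounded domain and let $0\le u\in S^1_0(\Omega)$ solve $-\LH u=f(x,u)$, where $|f(x,u)|\le C(u+u^p)$ and $1<p<\frac{Q+2}{Q-2}$. Then $u$ is bounded. It is either zero or positive by Harnack's inequality, and it is smooth in $\Omega$ if $f$ is smooth for $u>0$.
\end{itemize}

The horizontal perimeter $\Per(A)$ is the total variation of $\gH\mathbf 1_A$, and total variation is lower semicontinuous in $L^1$. If $A=\{h>0\}$ is bounded, $h$ is $C^1$, and its Euclidean gradient $Dh$ does not vanish on $\partial A$, then
\begin{equation}\label{per}
\Per(A)=\int_{\partial A}\frac{|\gH h|}{|Dh|}\,d\mathcal H^{2n}.
\end{equation}
We also need two deeper results. A set is called cylindrical if its indicator function is.

\begin{theorem}[Monti \cite{Mo}]\label{T:monti}
Let $\gamma=\Per(P_1)/|P_1|^{(Q-1)/Q}$. Every cylindrical set $A\subset\Hn$ with $0<|A|<\infty$ satisfies $\Per(A)\ge\gamma|A|^{(Q-1)/Q}$. Equality holds only if, up to a null set, $A=(0,t_0)P_r$ for some $t_0\in\R$ and $r>0$.
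\end{theorem}

The second is a weakened form of the sharp two-sided heat kernel estimate.

\begin{theorem}[H.-Q. Li \cite{HQL}, Eldredge \cite{El}]\label{T:heat}
There is $c>0$ such that the kernel $p_s$ of $e^{s\LH}$ satisfies, for all $s>0$ and $x,y\in\Hn$,
\[
p_s(x,y)\ge c\,s^{-Q/2}\Big(1+\frac{d(x,y)}{\sqrt s}\Big)^{-1}\exp\Big(-\frac{d(x,y)^2}{4s}\Big).
\]
\end{theorem}

Our main results are as follows.

\begin{theorem}\label{T:metric}
Let $n\ge1$. There is $\lambda_*\in(0,\sqrt2\,\pi n)$ such that, for every $\lambda\in(\lambda_*,\sqrt2\,\pi n)$ and all sufficiently small $\ve>0$, the equation
\begin{equation}\label{cubic}
-\ve^2\LH u=u(1-u)(2u-1+\ve\lambda)
\end{equation}
has a solution $u\in S^1_0(B)\cap C^\infty(B)$, with $0<u<1$ in $B$, which is not cylindrical.
\end{theorem}

\begin{theorem}\label{T:koranyi}
Let $n\ge1$ and $1<p<\frac{Q+2}{Q-2}$. There are a smooth nonincreasing function $h:[0,\infty)\to[0,1]$, constant near $0$, and a nonnegative function $k\in C_c^\infty(0,\infty)$ with the following property. For all sufficiently large $R$, the problem
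\begin{equation}\label{kor}
-\LH u=-u+u^p+h(\rho)k(u)\ \text{ in }K_R,\qquad u>0\ \text{ in }K_R,\qquad u=0\ \text{ on }\partial K_R
\end{equation}
has a least energy solution. Every such solution belongs to $C^\infty(K_R)\cap C(\overline{K_R})$ and satisfies $u(-z,t)\not\equiv u(z,t)$.
\end{theorem}

Theorem \ref{T:intro} follows by taking $\mu=2/\ve^2$ and $a=(1-\ve\lambda)/2$ in (1), and by replacing $u$ with $u\circ\delta_R$ in (2).

\section{Comparison of balls}

Fix $\zeta\in\mathbb C^n$ with $|\zeta|=1/20$, and put $g=(\zeta,0)$. The next proposition shows that a thin enough set which touches $\partial B$ at both poles is moved into the interior of $B$ by $g$.

\begin{proposition}\label{P:shift}
Let $A\subset\{|z|\le\pi^{-1/2},\ |t|\le1/\pi\}$, and suppose that $|t|<1/\pi$ whenever $(z,t)\in A$ and $z\ne0$. Then $gA\subset B$.
\end{proposition}

\begin{proof}
Every $r\in[0,2/\pi]$ can be written as $r=\sin\theta/\theta$ with $\theta\in[\pi/2,\pi]$. Since $\cos\theta\le0$ and $\pi-\theta\ge\sin\theta$, formula \eqref{ball} gives
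\begin{equation}\label{cone}
\tau(r)\ge\frac1\theta=\frac1\pi+\frac{\pi-\theta}{\pi\theta}\ge\frac{1+r}{\pi}.
\end{equation}
Let $(z,t)\in A$ and $(w,t')=g(z,t)$. Then $w=z+\zeta$ and $t'=t+2\operatorname{Im}\zeta\cdot\overline w$, so that
\[
|w|\le\pi^{-1/2}+\tfrac1{20}<\tfrac2\pi,\qquad |t'|\le|t|+\tfrac1{10}|w|.
\]
If $w\neq0$, then $|t'|<(1+|w|)/\pi\le\tau(|w|)$ by \eqref{cone}. If $w=0$, then $z=-\zeta\ne0$ and $|t'|=|t|<1/\pi=\tau(0)$.
\end{proof}

\begin{corollary}\label{C:balls}
Let $R_0=\sqrt2/\pi$.
\begin{enumerate}
\item There is $R_1>R_0$ such that $g\overline{P_{R_1}}\subset B$. If $R>R_0$, no set $(0,t_0)P_R$ is contained in $\overline B$.
\item There is $\vartheta<1$ such that, for every $r>0$, the ball $K_r$ is contained in a metric ball of radius $\vartheta\sqrt\pi\,r$. Every point of the axis is at distance at least $\sqrt\pi\,r$ from one of the poles $(0,\pm r^2)$ of $K_r$.
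\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{P:shift} applies to the compact sets $\overline{P_{R_0}}$ and $\overline{K_{\pi^{-1/2}}}$. As $B$ is open, this gives $R_1$, and it gives $\vartheta<1$ with $K_{\pi^{-1/2}}\subset B(g^{-1},\vartheta)$. The case of general $r$ follows by dilation. The axis meets $(0,t_0)P_R$ in a segment of Euclidean length $\pi R^2$, and $\overline B$ in a segment of length $2/\pi=\pi R_0^2$. This proves the rest of (1). The rest of (2) follows from $d((0,t),(0,t'))=\sqrt{\pi|t-t'|}$.
\end{proof}

\section{Energy barriers for cylindrical functions}

In this section and the next we fix $R\in(R_0,R_1)$ and set
\[
\lambda=\frac{2n}{R},\qquad m=|P_R|,\qquad j(s)=\Per(P_s)-\lambda|P_s|=s^{Q-1}\Per(P_1)-\lambda s^Q|P_1|.
\]
Thus $\lambda$ is an arbitrary point of $(\lambda_*,\sqrt2\,\pi n)$, where $\lambda_*=2n/R_1$. By \eqref{per} and an integration by parts,
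\[
\Per(P_1)=4|\mathbb S^{2n-1}|\int_0^1\frac{s^{2n}\,ds}{\sqrt{1-s^2}},\qquad |P_1|=\frac{4|\mathbb S^{2n-1}|}{2n}\int_0^1\frac{s^{2n+2}\,ds}{\sqrt{1-s^2}}.
\]
Hence $(Q-1)\Per(P_1)=2nQ|P_1|$. It follows that $j$ is strictly increasing on $[0,R]$ and strictly decreasing on $[R,\infty)$.

Let $\Omega$ be a bounded open set, and let $\mathcal X(\Omega)=\{u\in S^1_0(\Omega):0\le u\le1\}$. The function $G(s)=3s^2-2s^3$ is an increasing bijection of $[0,1]$. For $u\in\mathcal X(\Omega)$ we define
\[
E_\ve(u)=3\int\Big(\ve|\gH u|^2+\frac{u^2(1-u)^2}{\ve}\Big),\qquad V(u)=\int G(u),\qquad J_\ve=E_\ve-\lambda V.
\]
The Euler--Lagrange equation of $J_\ve$ is \eqref{cubic}. When $\Omega$ is cylindrical, we put
\[
b_\ve(\Omega)=\inf\{J_\ve(u):u\in\mathcal X(\Omega)\text{ is cylindrical and }V(u)=m\},
\]
with $\inf\varnothing=+\infty$.

\begin{proposition}\label{P:barrier}
For every bounded cylindrical open set $\Omega$, one has $\liminf_{\ve\to0}b_\ve(\Omega)\ge j(R)$. For $\Omega=B$ the inequality is strict.
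\end{proposition}

\begin{proof}
Let $b$ denote the lower limit, which we may assume finite. Choose $\ve_i\to0$ and cylindrical $u_i\in\mathcal X(\Omega)$ with $V(u_i)=m$ and $J_{\ve_i}(u_i)\to b$. We have
\[
\int|\gH G(u_i)|=6\int u_i(1-u_i)|\gH u_i|\le E_{\ve_i}(u_i)\longrightarrow b+\lambda m,
\]
and $\int u_i^2(1-u_i)^2\to0$. By (i), a subsequence of $G(u_i)$ converges in $L^1$ to the indicator function of a cylindrical set $A\subset\Omega$, with $|A|=m$ and $\Per(A)\le b+\lambda m$. Theorem \ref{T:monti} gives
\[
b\ge\Per(A)-\lambda m\ge\Per(P_R)-\lambda m=j(R).
\]
If $b=j(R)$, then $A$ agrees up to a null set with an open set $(0,t_0)P_R$, which must then lie in $\overline\Omega$. For $\Omega=B$ this contradicts Corollary \ref{C:balls}.
\end{proof}

We next construct a path of diffuse Pansu balls whose energy almost stays below $j(R)$.

\begin{proposition}\label{P:path}
Let $\eta>0$. For all sufficiently small $\ve$, there are cylindrical functions $\varphi_s\in\mathcal X(P_{R_1})$, $0\le s\le R_1$, depending continuously on $s$ in $L^2$, such that
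\[
\varphi_0=0,\qquad V(\varphi_{R_1})>m,\qquad J_\ve(\varphi_s)\le j(s)+\eta\quad\text{for all }s.
\]
\end{proposition}

\begin{proof}
The function $h_0=\phi(|z|)^2-t^2$ is positive in $P_1$ and vanishes on $\partial P_1$. Since $(\phi^2)'(s)\to-8$ as $s\to1$, it extends to a $C^1$ function near $\overline{P_1}$, with $Dh_0\ne0$ on $\partial P_1$. Given $\sigma>0$, choose a smooth positive cylindrical function $\omega$ such that
\[
|\gH h_0|<\omega<|\gH h_0|+\sigma\quad\text{on }\partial P_1 .
\]
Let $h_1=h_0/\omega$ in $P_1$ and $h_1=0$ elsewhere. Then $|\gH h_1|\le1$ at the points of $P_1$ close to $\partial P_1$. Moreover, by \eqref{per},
\[
\lim_{y\to0^+}\int_{\{h_1=y\}}\frac{d\mathcal H^{2n}}{|Dh_1|}=\int_{\partial P_1}\frac{\omega}{|Dh_0|}\,d\mathcal H^{2n}\le\Per(P_1)+C_0\sigma,
\]
where $C_0$ depends only on $n$.

A solution of $q'=q(1-q)$ with values in $(0,1)$ satisfies $3\int_\R(q'^2+q^2(1-q)^2)=1$. By truncating and translating it, we obtain a Lipschitz function $q:[0,\infty)\to[0,1]$ and a number $\ell$ such that
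\[
q(0)=0,\qquad q=1\text{ on }[\ell,\infty),\qquad 3\int_0^\ell\big(q'^2+q^2(1-q)^2\big)\le1+\sigma .
\]
For $\nu>0$ put $\psi_\nu=q(h_1/\nu)\in\mathcal X(P_1)$. The Euclidean coarea formula and dominated convergence give
\begin{equation}\label{recovery}
\limsup_{\nu\to0}E_\nu(\psi_\nu)\le(1+\sigma)(\Per(P_1)+C_0\sigma),\qquad \lim_{\nu\to0}V(\psi_\nu)=|P_1|.
\end{equation}
We also have $E_\nu(\psi_\nu)\le C\nu^{-1}|\{0<h_1<\ell\nu\}|\le C_\sigma$ for all $\nu>0$.

Set $\varphi_0=0$, and $\varphi_s=\psi_{\ve/s}\circ\delta_{1/s}$ for $s>0$. This path is continuous in $L^2$ by dominated convergence, and
\[
E_\ve(\varphi_s)=s^{Q-1}E_{\ve/s}(\psi_{\ve/s}),\qquad V(\varphi_s)=s^QV(\psi_{\ve/s}).
\]
First fix $\sigma$ so that the first bound in \eqref{recovery} is at most $\Per(P_1)+\frac12\eta R_1^{1-Q}$. Then fix $s_0\in(0,R)$ with $C_\sigma s_0^{Q-1}\le\eta$. For $s\le s_0$ we have $J_\ve(\varphi_s)\le\eta\le j(s)+\eta$. On $[s_0,R_1]$ the ratio $\ve/s$ tends to zero uniformly, so \eqref{recovery} gives the required bound for small $\ve$. Finally, $V(\varphi_{R_1})\to|P_{R_1}|>m$ as $\ve\to0$.
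\end{proof}

\section{Symmetry breaking in the metric ball}

After translation by $g$, the path of Proposition \ref{P:path} lies in $\mathcal X(B)$ and crosses $\{V=m\}$ at an energy which no cylindrical path can achieve. We use an order preserving iteration to deduce that some solution is not cylindrical.

Fix $\ve>0$ and write \eqref{cubic} as $-\LH u=f(u)$. Choose $M>\max_{[0,1]}|f'|$. Then $f_M(s)=Ms+f(s)$ increases from $0$ to $M$ on $[0,1]$. For a bounded open set $\Omega$ and a measurable $u:\Omega\to[0,1]$, let $T_\Omega u\in S^1_0(\Omega)$ be the solution of
\[
(M-\LH)\,T_\Omega u=f_M(u).
\]
By the weak maximum principle, $T_\Omega u$ belongs to $\mathcal X(\Omega)$ and is nondecreasing in both $u$ and $\Omega$. The construction commutes with left translations and rotations. The fixed points of $T_\Omega$ are the solutions of \eqref{cubic} in $\mathcal X(\Omega)$.

\begin{proposition}\label{P:T}
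The map $T=T_\Omega$ has the following properties.
\begin{enumerate}
\item It is continuous from the $L^2$ topology to both $S^1_0(\Omega)$ and $L^\infty(\Omega)$.
\item For every $u\in\mathcal X(\Omega)$, a subsequence of $(T^iu)$ converges in $L^\infty$ to a fixed point $u_*$ with $J_\ve(u_*)\le J_\ve(u)$.
\item If $\Omega$ and $u\in\mathcal X(\Omega)$ are cylindrical and $J_\ve(u)<b_\ve(\Omega)$, then the numbers $V(T^iu)-m$, $i\ge0$, are all positive or all negative.
\end{enumerate}
\end{proposition}

\begin{proof}
Continuity into $S_0^1(\Omega)$ follows from the energy estimate, since $f_M$ is Lipschitz. The function $\rho^{2-Q}$ is locally in $L^{Q/(Q-1)}$, so comparison with the fundamental solution gives
\[
\|Tu-Tv\|_\infty\le C\|f_M(u)-f_M(v)\|_{L^Q}\le C'\|u-v\|_{L^2}^{2/Q}.
\]
This proves (1).

Let $\langle u,v\rangle_M=\int(\gH u\cdot\gH v+Muv)$, and let $F_M$ be the primitive of $f_M$ vanishing at $0$. It is convex on $[0,1]$, and
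\[
J_\ve(u)=6\ve\Big(\tfrac12\|u\|_M^2-\int F_M(u)\Big).
\]
For $u\in\mathcal X(\Omega)$ and $w=Tu-u$, we have $\int f_M(u)w=\langle Tu,w\rangle_M$. By convexity, for $0\le s\le1$,
\begin{equation}\label{descent}
J_\ve(u+sw)-J_\ve(u)\le6\ve\Big(s\langle u,w\rangle_M+\frac{s^2}2\|w\|_M^2-s\langle Tu,w\rangle_M\Big)\le-3\ve s\|w\|_M^2 .
\end{equation}
As $J_\ve\ge-\lambda|\Omega|$, it follows that $\|T^{i+1}u-T^iu\|_M\to0$. The iterates are bounded in $S^1_0(\Omega)$, so a subsequence $T^{i_l}u$ converges in $L^2$ to some $u_*$. By (1), $T^{i_l+1}u\to Tu_*$ in $S^1_0(\Omega)$ and in $L^\infty$. Hence $Tu_*=u_*$ and $J_\ve(u_*)\le J_\ve(u)$, which is (2).

In the situation of (3), the polygonal path through $u,Tu,T^2u,\dots$ consists of cylindrical elements of $\mathcal X(\Omega)$. Their energy is less than $b_\ve(\Omega)$ by \eqref{descent}. Thus the continuous function $V-m$ does not vanish along this path.
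\end{proof}

\begin{proof}[Proof of Theorem \ref{T:metric}]
Recall that $j(R_1)<j(R)$. By Proposition \ref{P:barrier}, there is $\eta>0$ such that, for all small $\ve$,
\begin{equation}\label{gaps}
j(R)+\eta<b_\ve(B),\qquad j(R_1)+\eta<b_\ve(P_{R_1}).
\end{equation}
Fix such an $\ve$, small enough for Proposition \ref{P:path} to apply. Write $T=T_B$ and $u_s(x)=\varphi_s(g^{-1}x)$. By Corollary \ref{C:balls} and \eqref{gaps},
\[
u_s\in\mathcal X(B),\qquad J_\ve(u_s)<b_\ve(B)\qquad\text{for }0\le s\le R_1 .
\]
Let $\Sigma_-$ be the set of $s\in[0,R_1]$ such that $V(T^iu_s)<m$ for all large $i$. Define $\Sigma_+$ in the same way, with $V(T^iu_s)>m$. These sets are disjoint.

Neither is empty. Indeed $0\in\Sigma_-$, because $T0=0$. By \eqref{gaps} and Proposition \ref{P:T}(3), applied in $P_{R_1}$, we have $V(T_{P_{R_1}}^i\varphi_{R_1})>m$ for all $i$. Since $gP_{R_1}\subset B$, monotonicity gives
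\[
(T^iu_{R_1})(x)\ge\big(T^i_{P_{R_1}}\varphi_{R_1}\big)(g^{-1}x).
\]
As $V$ is nondecreasing and invariant under translations, $R_1\in\Sigma_+$.

Suppose now that every fixed point of $T$ is cylindrical. We show that each $s\in[0,R_1]$ has a neighborhood contained in $\Sigma_-$ or in $\Sigma_+$, which contradicts the connectedness of $[0,R_1]$.

Let $u_*$ be a fixed point obtained from $u_s$ by Proposition \ref{P:T}(2). It is cylindrical and $J_\ve(u_*)<b_\ve(B)$, so $V(u_*)\neq m$. Assume first that $V(u_*)<m$. For $\kappa>0$, the function
\[
w_\kappa=T\big(\min\{1,u_*+\kappa\}\big)
\]
is cylindrical, and it tends to $Tu_*=u_*$ in $S^1_0(B)$ as $\kappa\to0$. Fix $\kappa$ with $J_\ve(w_\kappa)<b_\ve(B)$ and $V(w_\kappa)<m$. By Proposition \ref{P:T}(3), $V(T^iw_\kappa)<m$ for all $i\ge0$.

Choose $l\ge1$ such that $\|T^lu_s-u_*\|_\infty<\kappa$. By Proposition \ref{P:T}(1), the same inequality holds for $u_{s'}$ when $s'$ is close to $s$. For such $s'$ we have $T^lu_{s'}\le\min\{1,u_*+\kappa\}$, and therefore
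\[
T^{l+1+i}u_{s'}\le T^iw_\kappa\qquad\text{for all }i\ge0 .
\]
Hence $s'\in\Sigma_-$. If $V(u_*)>m$, the same argument with $w_\kappa=T(\max\{0,u_*-\kappa\})$ shows that all $s'$ close to $s$ belong to $\Sigma_+$.

Thus \eqref{cubic} has a solution $u\in\mathcal X(B)$ which is not cylindrical. It is smooth and positive by (iii). Harnack's inequality applied to $1-u$ gives $u<1$.
\end{proof}

\begin{remark}
The proof applies without change to every cylindrical domain $\Omega$ with $gP_{R_1}\subset\Omega\subset B$, since then $b_\ve(\Omega)\ge b_\ve(B)$. In particular, the conclusion persists when the two singular points of $\partial B$ are smoothed out. The isoperimetric inequality was used only for cylindrical sets.
\end{remark}

\section{Decay estimates for ground states}

From now on $1<p<\frac{Q+2}{Q-2}$ is fixed. We call $u$ \emph{even} if $u(-z,t)=u(z,t)$. For $u\in S^1$ let
\[
I_0(u)=\frac12\|u\|^2-\frac1{p+1}\int u_+^{p+1},
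\]
and set
\[
\mathcal N=\Big\{u\in S^1\setminus\{0\}:u\ge0,\ \|u\|^2=\int u^{p+1}\Big\},\qquad S=\inf_{u\neq0}\frac{\|u\|^2}{\|u\|^2_{L^{p+1}}}>0,\qquad N=S^{\frac{p+1}{p-1}}.
\]
Every nonzero $u\ge0$ has a unique multiple in $\mathcal N$, and this multiple maximizes $I_0$ on the ray through $u$. We have
\[
c_0:=\inf_{\mathcal N}I_0=\Big(\frac12-\frac1{p+1}\Big)N .
\]
The set $\mathcal G$ of minimizers, called \emph{ground states}, is invariant under left translations. Each $U\in\mathcal G$ attains $S$, solves $-\LH U+U=U^p$ weakly, and satisfies $\int U^{p+1}=N$. We shall not need to know whether ground states are unique or symmetric.

The first statement is the usual concentration-compactness argument of Lions \cite{Lio}.

\begin{proposition}\label{P:cc}
If $u_i\in\mathcal N$ and $I_0(u_i)\to c_0$, then there are $g_i\in\Hn$ such that a subsequence of $u_i(g_i\,\cdot)$ converges in $S^1$ to an element of $\mathcal G$. In particular $\mathcal G\ne\varnothing$.
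\end{proposition}

\begin{proof}
Cover $\Hn$ by unit balls whose doubles have bounded overlap. Summing the local Sobolev inequalities gives
\[
\int u_i^{p+1}\le C\|u_i\|^2\sup_x\|u_i\|^{p-1}_{L^{p+1}(B(x,1))}.
\]
After translating and passing to a subsequence, we may therefore assume by (i) that $u_i\to U\neq0$ weakly in $S^1$ and almost everywhere. Write $\int U^{p+1}=\theta N$, where $0<\theta\le1$. The Brezis--Lieb lemma \cite{BrL} gives $\int|u_i-U|^{p+1}\to(1-\theta)N$. Since $SN^{2/(p+1)}=N$, we obtain
\[
N=\|U\|^2+\lim\|u_i-U\|^2\ge N\big(\theta^{\frac2{p+1}}+(1-\theta)^{\frac2{p+1}}\big).
\]
This forces $\theta=1$. Then $\|U\|^2\ge N$, so $\|u_i-U\|\to0$ and $U\in\mathcal G$.
\end{proof}

The next two bounds have matching exponential rates. The upper one is proved by Agmon's method \cite{Ag}.

\begin{proposition}\label{P:decay}
\begin{enumerate}
\item For each $U\in\mathcal G$ there is $c>0$ such that, for all $r\ge1$,
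\[
U\ge c\,r^{-(Q+1)/2}e^{-r}\quad\text{a.e. in }B(0,r).
\]
\item For each $\alpha\in(0,1)$ there is $C_\alpha$ with the following property. For every even $U\in\mathcal G$, there is a point $y$ of the axis such that
\[
\int e^{2\alpha d(y,x)}U(x)^2\,dx\le C_\alpha .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $0\le\psi\in C_c^\infty(\Hn)$, the equation of $U$ gives
\[
\frac{d}{ds}\Big(e^{-s}\int U\,e^{s\LH}\psi\Big)=-e^{-s}\int U^p\,e^{s\LH}\psi\le0 .
\]
Hence $U\ge e^{-s}e^{s\LH}U$. Choose $\ell$ with $\int_{B(0,\ell)}U>0$, and take $s=r/2$. By Theorem \ref{T:heat}, for almost every $x\in B(0,r)$,
\[
U(x)\ge c'\,r^{-(Q+1)/2}\exp\Big(-\frac r2-\frac{(r+\ell)^2}{2r}\Big)\ge c\,r^{-(Q+1)/2}e^{-r}.
\]

(2) Fix $\kappa\in(0,N/2)$ such that $\kappa^{\frac{p-1}{p+1}}\le\frac12(1-\alpha^2)S$. By Proposition \ref{P:cc}, applied to sequences in $\mathcal G$, there is $\ell$ such that every $U\in\mathcal G$ admits a point $x_U=(z_U,t_U)$ with
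\[
\int_{\Hn\setminus B(x_U,\ell)}U^{p+1}\le\kappa .
\]
For $L>0$ let $\xi=\alpha\min\{d(x_U,\cdot),L\}$ and $w=e^\xi U$. We have $|\gH\xi|\le\alpha$ almost everywhere. Testing the equation with $e^{2\xi}U$ and using H\"older's inequality outside $B(x_U,\ell)$, we find
\[
(1-\alpha^2)\|w\|^2\le\|w\|^2-\int|\gH\xi|^2w^2=\int U^{p-1}w^2\le e^{2\alpha\ell}N+\kappa^{\frac{p-1}{p+1}}S^{-1}\|w\|^2 .
\]
The last term can be absorbed on the left. Letting $L\to\infty$ gives
\[
\int e^{2\alpha d(x_U,x)}U(x)^2\,dx\le\frac{2e^{2\alpha\ell}N}{1-\alpha^2}.
\]
If $U$ is even, each of the balls of radius $\ell$ centered at $(\pm z_U,t_U)$ carries more than half of $\int U^{p+1}$. These balls therefore meet, and so $|z_U|<\ell$. The point $y=(0,t_U)$ satisfies $d(y,x_U)=|z_U|<\ell$, and (2) follows from the triangle inequality.
\end{proof}

Together with the comparison of balls, these bounds show that even ground states are not the ones which are largest throughout a big Kor\'anyi ball.

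\begin{corollary}\label{C:gap}
There are $r>0$, $\beta>0$ and $U_0\in\mathcal G$ such that $U_0\ge4\beta$ a.e. in $K_r$, while no even $U\in\mathcal G$ satisfies $U\ge\beta$ a.e. in $K_r$.
\end{corollary}

\begin{proof}
Fix one ground state. By Corollary \ref{C:balls}(2) and Proposition \ref{P:decay}(1), for every large $r$ it has a left translate $U_0$ such that
\[
U_0\ge4\beta\ \text{ a.e. in }K_r,\qquad \beta=c\,r^{-(Q+1)/2}e^{-\vartheta\sqrt\pi\,r},
\]
where $c>0$ does not depend on $r$. Choose $\alpha\in(0,1)$ with $\alpha^2>\vartheta$.

Suppose that an even $U\in\mathcal G$ satisfies $U\ge\beta$ a.e. in $K_r$, and let $y$ be given by Proposition \ref{P:decay}(2). One of the poles $x_0$ of $K_r$ satisfies $d(y,x_0)\ge\sqrt\pi\,r$. The set $K_r\cap B(x_0,(1-\alpha)\sqrt\pi\,r)$ has measure at least $c'r^Q$ by scaling, and $d(y,\cdot)\ge\alpha\sqrt\pi\,r$ on it. Thus
\[
C_\alpha\ge c'r^Q\beta^2e^{2\alpha^2\sqrt\pi\,r}=c'c^2\,r^{-1}e^{2(\alpha^2-\vartheta)\sqrt\pi\,r}.
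\]
None of the constants depends on $r$ or $U$, so this is impossible once $r$ is large.
\end{proof}

\section{Symmetry breaking in the Kor\'anyi ball}

We now add to $I_0$ a small term which favors functions that are large throughout $K_r$.

\begin{proof}[Proof of Theorem \ref{T:koranyi}]
\emph{Step 1: the nonlinearity.} Let $r,\beta,U_0$ be as in Corollary \ref{C:gap}. Choose a smooth nonincreasing $h:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and is positive exactly on $[0,r)$. Choose a smooth nondecreasing $\chi$ on $\R$ with $\chi=0$ on $(-\infty,\beta]$ and $\chi=1$ on $[2\beta,\infty)$. Put
\[
\Phi(u)=\int h(\rho)\chi(u),\qquad A=\int h(\rho)>0 .
\]
The functional $\Phi$ is continuous on $L^2(K_r)$, and $0\le\Phi\le A$. Moreover,
\begin{equation}\label{sat}
u\ge2\beta\text{ a.e. in }K_r\quad\Longrightarrow\quad\Phi(u)=A\quad\Longrightarrow\quad u\ge\beta\text{ a.e. in }K_r .
\end{equation}
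Fix $\sigma>0$ so small that
\begin{equation}\label{small}
\sigma A<c_0-I_0(U_0/2),\qquad \sigma\,\Big|\Big(\frac{\chi'(s)}s\Big)'\Big|<(p-1)s^{p-2}\quad\text{for }\beta\le s\le2\beta .
\end{equation}
We take $k=\sigma\chi'$. The energy functional of \eqref{kor} is then $I=I_0-\sigma\Phi$, restricted to $S^1_0(K_R)$.

\emph{Step 2: least energy solutions.} Define
\[
c_R=\inf\Big\{\max_{s\ge0}I(sv):v\in S^1_0(K_R),\ v\ge0,\ v\ne0\Big\}.
\]
Let $u\neq0$ be a critical point of $I$. Testing with its negative part shows that $u\ge0$. By \eqref{small}, the function $s\mapsto(s^p+h(\rho)k(s))/s$ is strictly increasing at every point of $\Hn$. Therefore
\begin{equation}\label{ray}
I(u)=\max_{s\ge0}I(su)\ge c_R .
\end{equation}
Since $p$ is subcritical and $k$ has compact support in $(0,\infty)$, the functional $I$ has the mountain pass geometry and satisfies the Palais--Smale condition. The mountain pass theorem \cite{AR} gives a nonzero critical point. Its energy is at most $c_R$, because rays are admissible paths. Thus least energy solutions exist, and their energy is $c_R$.

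By (iii), these solutions are bounded, positive and smooth in $K_R$. To see that such a solution $u$ vanishes continuously on the boundary, let $x_0=(z_0,t_0)\in\partial K_R$. Since $|z|^4+t^2$ is strictly convex, there is an affine function $l$ which vanishes at $x_0$ and is positive on $\overline{K_R}\setminus\{x_0\}$. Note that $\LH l=0$. Choose $C$ with $4nC\ge\sup|\LH u|$. Given $\eta>0$, the function
\[
w=\eta+C_\eta\,l-C|z-z_0|^2
\]
is nonnegative on $\overline{K_R}$ if $C_\eta$ is large, and $-\LH w=4nC$. The weak maximum principle gives $u\le w$. As $\eta$ is arbitrary, $u(x)\to0$ when $x\to x_0$.

\emph{Step 3: an upper bound for $c_R$.} Let $\psi\in C_c^\infty(K_1)$, with $0\le\psi\le1$ and $\psi=1$ on $K_{1/2}$. The functions $U_R=(\psi\circ\delta_{1/R})U_0$ belong to $S^1_0(K_R)$ and tend to $U_0$ in $S^1$ as $R\to\infty$. For $R\ge2r$ they agree with $U_0$ on $K_r$, so \eqref{sat} gives $\Phi(sU_R)=A$ for $s\ge1/2$. Consequently
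\[
\max_{s\ge1/2}I(sU_R)\le c_0-\sigma A+o(1),\qquad \max_{0\le s\le1/2}I(sU_R)\le I_0(U_0/2)+o(1).
\]
By \eqref{small}, we conclude that
\begin{equation}\label{upper}
\limsup_{R\to\infty}c_R\le c_0-\sigma A .
\end{equation}

\emph{Step 4: loss of symmetry.} Suppose that, for a sequence $R_i\to\infty$, there are even least energy solutions $u_i$ in $K_{R_i}$. Let $v_i\in\mathcal N$ be the multiple of $u_i$ which lies in $\mathcal N$. By \eqref{ray} we have $I(v_i)\le I(u_i)=c_{R_i}$. Hence \eqref{upper} gives
\[
\big(I_0(v_i)-c_0\big)+\sigma\big(A-\Phi(v_i)\big)\le o(1).
\]
Both terms on the left are nonnegative, so $I_0(v_i)\to c_0$ and $\Phi(v_i)\to A$.

By Proposition \ref{P:cc}, we may pass to a subsequence for which $v_i(g_i\,\cdot)$ converges in $S^1$ to a ground state. The sequence $(g_i)$ is bounded. Otherwise a subsequence of $(v_i)$ would tend to zero in $L^2(K_r)$, and $\Phi(v_i)$ would tend to $0$ along it. After a further extraction, $(g_i)$ converges, and $v_i$ converges in $L^2(\Hn)$ to some $U\in\mathcal G$.

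This ground state is even and satisfies $\Phi(U)=A$. By \eqref{sat}, $U\ge\beta$ almost everywhere in $K_r$, which contradicts Corollary \ref{C:gap}.
\end{proof}

\begin{remark}\label{R:open}
Every sufficiently small $\sigma>0$ is admissible, with the threshold for $R$ depending on $\sigma$. So symmetry is lost for perturbations of the equation $-\LH u+u=u^p$ which are arbitrarily small in any $C^j$ norm.

We have not been able to remove the dependence on $\rho$ altogether, and the argument of Section 5 cannot do so. For a cylindrical set $E$, the set $\{x:xE\subset K_1\}$ is invariant under rotations. It is also convex, because $K_1$ is convex and the product $xy$ is affine in $x$. Hence it meets the axis whenever it is not empty, and Corollary \ref{C:balls}(1) has no counterpart with $K_1$ in place of $B$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes 29, Princeton University Press, 1982.

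\bibitem{Am} H. Amann, \emph{Fixed point equations and nonlinear eigenvalue problems in ordered Banach spaces}, SIAM Rev. 18 (1976), 620--709.

\bibitem{AR} A. Ambrosetti and P. H. Rabinowitz, \emph{Dual variational methods in critical point theory and applications}, J. Funct. Anal. 14 (1973), 349--381.

\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{BiL} I. Birindelli and E. Lanconelli, \emph{A negative answer to a one-dimensional symmetry problem in the Heisenberg group}, Calc. Var. Partial Differential Equations 18 (2003), 357--372.

\bibitem{BP} I. Birindelli and J. Prajapat, \emph{Nonlinear Liouville theorems in the Heisenberg group via the moving plane method}, Comm. Partial Differential Equations 24 (1999), 1875--1890.

\bibitem{BrL} H. Brezis and E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983), 486--490.

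\bibitem{CDG} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993), 1765--1794.

\bibitem{CLMR} G. Catino, Y. Y. Li, D. D. Monticelli and A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.

\bibitem{Co} C. V. Coffman, \emph{A nonlinear boundary value problem with many positive solutions}, J. Differential Equations 54 (1984), 429--437.

\bibitem{El} N. Eldredge, \emph{Precise estimates for the subelliptic heat kernel on H-type groups}, J. Math. Pures Appl. 92 (2009), 52--85.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974), 429--522.

\bibitem{GL} N. Garofalo and E. Lanconelli, \emph{Existence and nonexistence results for semilinear equations on the Heisenberg group}, Indiana Univ. Math. J. 41 (1992), 71--98.

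\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996), 1081--1144.

\bibitem{GV} N. Garofalo and D. Vassilev, \emph{Symmetry properties of positive entire solutions of Yamabe-type equations on groups of Heisenberg type}, Duke Math. J. 106 (2001), 411--448.

\bibitem{Ga} B. Gaveau, \emph{Principe de moindre action, propagation de la chaleur et estim\'ees sous elliptiques sur certains groupes nilpotents}, Acta Math. 139 (1977), 95--153.

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{JL} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988), 1--13.

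\bibitem{HQL} H.-Q. Li, \emph{Estimations asymptotiques du noyau de la chaleur sur les groupes de Heisenberg}, C. R. Math. Acad. Sci. Paris 344 (2007), 497--502.

\bibitem{JLi} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

\bibitem{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145 and 223--283.

\bibitem{MT} V. Martino and G. Tralli, \emph{Overdetermined problems for gauge balls in the Heisenberg group}, arXiv:2310.10389.

\bibitem{MM} L. Modica and S. Mortola, \emph{Un esempio di $\Gamma$-convergenza}, Boll. Un. Mat. Ital. B 14 (1977), 285--299.

\bibitem{Mo} R. Monti, \emph{Heisenberg isoperimetric problem. The axial case}, Adv. Calc. Var. 1 (2008), 93--121.

\bibitem{MSC} R. Monti and F. Serra Cassano, \emph{Surface measures in Carnot--Carath\'eodory spaces}, Calc. Var. Partial Differential Equations 13 (2001), 339--376.

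\bibitem{Ri} S. Rigot, \emph{Counter example to the Besicovitch covering property for some Carnot groups equipped with their Carnot--Carath\'eodory metric}, Math. Z. 248 (2004), 827--848.

\bibitem{SSW} D. Smets, J. Su and M. Willem, \emph{Non-radial ground states for the H\'enon equation}, Commun. Contemp. Math. 4 (2002), 467--480.

\bibitem{ZCWZ} S. Zhang, J. Chen, J. Wang and T. Zhong, \emph{A Liouville theorem for the Lane--Emden system on the Heisenberg group under Hopf circle symmetry}, arXiv:2612.42571.

\bibitem{Sing} \emph{Global classification and asymptotics for the CR Yamabe equation with an isolated singularity}, preprint, arXiv:2612.26787.

\bibitem{GS} \emph{Uniqueness and nondegeneracy of ground states on high-dimensional Heisenberg groups}, preprint, arXiv:2612.28836.

\end{thebibliography}

\end{document}
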